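\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Cone}{{\rm Cone}_\omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ulim}{\lim\nolimits_\omega}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{A finitely presented group with universal asymptotic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 20F69; Secondary: 20F06, 20F65}
\keywords{asymptotic cone, fundamental group, Higman embedding, retract}

\begin{document}

\begin{abstract}
We construct one finitely presented $2$--generated group $G$ such that every separable length space $M$ embeds isometrically into every asymptotic cone of $G$. The image is a retract if $M$ is proper, and the embedding is $\pi_1$--injective if $M$ is uniformly locally simply connected. The fundamental group of each cone of $G$ retracts onto every countable group and contains every group of cardinality $\aleph_1$. The main tool is a version of the Higman embedding theorem in which all cones of the subgroup are retracts of those of the ambient group. We also prove that a countable fundamental group of an asymptotic cone of a finitely generated group is abelian.
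\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finitely generated group with a word metric. Dividing the metric by numbers $d_n\to\infty$ and passing to the limit along an ultrafilter $\omega$ produces a complete geodesic space $\Cone(G,d)$, an \emph{asymptotic cone} of $G$. Its fundamental group reflects the way in which long relations of $G$ follow from shorter ones. Gromov \cite{Gr} asked which groups are subgroups of such fundamental groups.

Erschler and Osin \cite{EO} showed that all countable groups are. Their theorem concerns metric spaces $M$ with the following properties:
\begin{enumerate}
\item[(M1)] $M$ is geodesic;
\item[(M2)] $M$ is a countable union of compact sets;
\item[(M3)] for some $\e>0$, all loops of diameter less than $\e$ are null--homotopic in $M$.
\end{enumerate}
For each such $M$ they find a $2$--generated group and a $\pi_1$--injective isometric embedding of $M$ into one of its cones. Dru\c tu and Sapir \cite[Section 7]{DS} refined the construction so that, for example when $M$ is compact, geodesic and locally contractible, the cone is tree--graded with pieces isometric to $M$. They realized the free product of continuum many copies of any countable group as the fundamental group of a cone. They also found one $2$--generated group which does this for all finitely presented groups, on different cones. In both papers the groups are given by infinite presentations, and the scales are chosen to fit the space.

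For finitely presented groups, the fundamental groups of cones have been studied in particular families. They can contain the Hawaiian earring group \cite{Bu} (see \cite{Ve} for a recent extension to Lie groups), and they can be rational vector spaces \cite{CT}. The last section of \cite{EO} remarks, without details, that each recursively presented group can be treated with some finitely presented group. To our knowledge, no finitely presented group was known to have all countable groups in the fundamental group of a cone.

We show that a single finitely presented group works for all spaces, all scales and all ultrafilters. Call a map \emph{short} if it is $1$--Lipschitz. For a pointed metric space $M$, let $M^\omega$ be the ultralimit of the constant sequence $M,M,\dots$. It contains $M$ diagonally, and it equals $M$ if $M$ is proper.

\begin{thm}\label{main}
There is a finitely presented group $G$, generated by two elements and equipped with the corresponding word metric, with the following property. For every asymptotic cone $\mathcal C=\Cone(G,d)$ and every pointed separable length space $M$, there are an isometric embedding $\iota\colon M\to\mathcal C$ and a short map $\rho\colon\mathcal C\to M^\omega$ such that $\rho\iota$ is the diagonal embedding. Moreover:
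\begin{enumerate}
\item[(a)] If $M$ satisfies {\rm (M3)}, then $\iota_*\colon\pi_1(M)\to\pi_1(\mathcal C)$ is injective.
\item[(b)] If $M$ is proper, then there is a short retraction of $\mathcal C$ onto $\iota(M)$. In particular, $\iota$ is split injective on all homotopy and homology groups.
\item[(c)] For arbitrary $M$ and $k\ge1$, an element of $\pi_k(M)$ killed by $\iota$ is killed by every isometric embedding of $M$ into any asymptotic cone of any metric space.
\end{enumerate}
\end{thm}

A space satisfying (M1) and (M2) is a separable length space, so the theorem of Erschler and Osin is a special case. Part (b) needs no local connectivity assumption; it applies, for instance, to the Menger curve with a geodesic metric. Part (c) says that the kernel of $\iota_*$ is always as small as possible.

\begin{cor}\label{cor}
Let $\mathcal C$ be any asymptotic cone of the group $G$ constructed for Theorem \ref{main}.
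\begin{enumerate}
\item[(a)] Every countable connected CW--complex is homotopy equivalent to a retract of $\mathcal C$. In particular, every countable group is a retract of $\pi_1(\mathcal C)$.
\item[(b)] Every group of cardinality at most $\aleph_1$ embeds into $\pi_1(\mathcal C)$.
\end{enumerate}
\end{cor}

A cone of a finitely generated group has at most continuum many loops. Under the Continuum Hypothesis, part (b) therefore completes the answer to Gromov's question: the subgroups that occur are exactly the groups of cardinality at most continuum.

Finite presentability comes from the next result, which is the main new ingredient.

\begin{thm}\label{higman}
Let $H$ be a recursively presented group with a fixed finite generating set. Then $H$ embeds into a finitely presented group $\widehat H$, isometrically for a suitable finite generating set of $\widehat H$, so that for all $\omega$ and $d$ there is a short retraction $\Cone(\widehat H,d)\to\Cone(H,d)$.
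\end{thm}

One may ask whether a given countable group can be the whole fundamental group of a cone. This is so for $\Z^n$ \cite{OOS} and for $\Z/p\Z$ \cite{CT}. Olshanskii, Osin and Sapir \cite[Problem 7.12]{OOS} asked for a non--abelian example. There is none.

\begin{thm}\label{abelian}
If the fundamental group of an asymptotic cone of a finitely generated group is countable, then it is abelian.
\end{thm}

Our starting point is the idea of \cite{EO}, which goes back to work of Olshanskii: approximate $M$ by finite graphs and label their edges by small cancellation words. We use all finite graphs of valence at most $4$, at all large scales. This gives a recursively presented group which does not depend on $M$. An undistorted embedding into a finitely presented group \cite{Ol} is not enough to finish, since loops may be filled in the larger cone. We use Higman's rope trick \cite{Hi}, \cite[Lemma IV.7.6]{LS}; its combination with \cite{Ol} was used by Osin and Ould Houcine \cite{OO} to study finite cut sets in cones. The trick involves an auxiliary group $L$ mapping onto $H$, which is usually the double of a free group along the group of relations. We replace the double by a group in which each relator of $H$ is padded with a much longer word. The map from a cone of $L$ to the cone of $H$ then factors through an $\R$--tree. Short maps to complete $\R$--trees always extend, and this yields the retraction.

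Section 2 contains preliminary material, and Section 3 provides the labelled graphs. Theorem \ref{higman} is proved in Section 4. The group $G$ and the maps $\iota$, $\rho$ are constructed in Section 5. The statements about homotopy groups, including Theorem \ref{abelian}, are proved in Section 6.

\section{Preliminaries}

\subsection{Asymptotic cones}
Throughout, $\omega$ is a non--principal ultrafilter on $\N$, and ``almost all $n$'' refers to $\omega$. The \emph{ultralimit} of pointed metric spaces $(X_n,o_n)$ consists of the sequences $(x_n)$ with $\ulim\dist(x_n,o_n)<\infty$. The distance is $\ulim\dist(x_n,y_n)$, and sequences at distance $0$ are identified. Ultralimits are complete, and ultralimits of geodesic spaces are geodesic. For $A_n\subseteq X_n$, the set of points represented by sequences with $x_n\in A_n$ is denoted by $\ulim A_n$.

A \emph{scaling sequence} is a sequence $d=(d_n)$ of positive reals with $\ulim d_n=\infty$. The cone $\Cone(X,d)$ is the ultralimit of the spaces $(X,\dist/d_n)$ with a fixed base point. A graph has the same cones as its vertex set. We call $X$ a \emph{short retract} of $Y$ if there are short maps $X\to Y\to X$, preserving base points, whose composition is the identity.

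We use two standard facts about trees. An ultralimit of geodesic spaces with $\delta_n$--slim triangles, where $\ulim\delta_n=0$, is a complete $\R$--tree. A complete $\R$--tree $T$ is \emph{injective}: every short map from a subset of a metric space to $T$ has a short extension to the whole space \cite{AP,Ki}.

Let $D$ be a closed Euclidean ball and $\delta$ a continuous pseudometric on $D$. A \emph{$\delta$--filling} of a continuous map $\gamma\colon\partial D\to X$ is an extension $f\colon D\to X$ such that $\dist(f(z),f(z'))\le\delta(z,z')$ for all $z,z'$. Thus $\gamma$ is null--homotopic if and only if it has a $\delta$--filling for some $\delta$.

\begin{lem}\label{fill}
Let $X$ be an ultralimit and $\gamma\colon\partial D\to X$ a continuous map. Suppose that for every finite $\Phi\subset D$ and every $\eta>0$ there is a map $f\colon\Phi\to X$ such that
$$\dist(f(z),f(z'))\le\delta(z,z')+\eta\ \text{ on }\Phi,\qquad \dist(f(z),\gamma(z))\le\eta\ \text{ on }\Phi\cap\partial D.$$
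Then $\gamma$ has a $\delta$--filling.
\end{lem}

\begin{proof}
Choose a dense sequence $z_1,z_2,\dots$ in $D$ which contains a dense subset of $\partial D$, with $z_1\in\partial D$. Let $f_m$ be the map given for $\Phi=\{z_1,\dots,z_m\}$ and $\eta=1/m$. Fix representing sequences $(f_{m,n}(z_i))_n$ of $f_m(z_i)$ and $(\gamma_n(z_i))_n$ of $\gamma(z_i)$. Let $I_m$ be the set of those $n\ge m$ for which the $n$th terms satisfy the inequalities for $f_m$ with $2/m$ in place of $1/m$. It contains almost all $n$. Let $m(n)$ be the largest $m$ with $n\in I_m$. Then $\ulim m(n)=\infty$. The points $f(z_i)=(f_{m(n),n}(z_i))_n$ satisfy the inequalities with $\eta=0$. Since $X$ is complete, $f$ extends to a $\delta$--filling.
\end{proof}

\begin{lem}\label{local}
Let $M$ be a length space satisfying {\rm (M3)}, and let $(\gamma_n)$ be an equicontinuous sequence of based loops in $M$. If the limit loop is null--homotopic in $M^\omega$, then almost all $\gamma_n$ are null--homotopic in $M$.
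\end{lem}

\begin{proof}
Let $f\colon D\to M^\omega$ extend the limit loop. Triangulate the disc $D$ so finely that $f$ sends adjacent vertices to points less than $\e/3$ apart, and each $\gamma_n$ sends boundary edges to sets of diameter less than $\e/3$. Represent the image of each vertex $v$ by a sequence $(f_n(v))$, with $f_n(v)=\gamma_n(v)$ on the boundary. For almost all $n$ we can extend $f_n$ to the edges, using $\gamma_n$ on the boundary and paths of length less than $\e/3$ elsewhere. By (M3) it then extends over the triangles.
\end{proof}

\subsection{Labelled graphs and van Kampen diagrams}
Let $\Gamma$ be a graph whose oriented edges are labelled by $a^{\pm1},b^{\pm1}$, opposite edges having inverse labels. The labelling is \emph{reduced} if distinct edges leaving a vertex have distinct labels. The group $G(\Gamma)$ is generated by $a,b$, and its relators are the labels of simple closed paths in $\Gamma$. A \emph{piece} is a path whose label is a reduced word read along two paths of $\Gamma$ that are not related by a label--preserving automorphism of $\Gamma$.

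We call $\Gamma$ \emph{admissible} if its labelling is reduced and, for each component $\Gamma_0$, there is a number $p(\Gamma_0)\ge1$ such that pieces in $\Gamma_0$ have length at most $p(\Gamma_0)$ and the girth of $\Gamma_0$ exceeds $12p(\Gamma_0)$. This implies the graphical small cancellation condition $Gr'(1/6)$, which has the following consequences \cite[Lemmas 2.15 and 2.4]{GS}.
\begin{enumerate}
\item[(G1)] Each label--preserving map from a component of $\Gamma$ to the Cayley graph $\Cay(G(\Gamma))$ is an isometric embedding.
\item[(G2)] Each word trivial in $G(\Gamma)$ is the boundary label of a van Kampen diagram in which every path common to the boundaries of two cells is a piece.
\end{enumerate}
Diagrams as in (G2) will be called \emph{reduced}. By (G1), the boundary of each cell is a simple closed path.

Contraction properties of embedded components are studied in \cite{ACGH}. We need the following explicit estimate, which we derive by Strebel's curvature count (cf.\ \cite[Lemma 2.14]{GS}).

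\begin{lem}\label{proj}
Let $\Gamma$ be admissible, let $Y\subseteq\Cay(G(\Gamma))$ be an embedded copy of a component $\Gamma_0$, and put $p=p(\Gamma_0)$. For $g\in G(\Gamma)$ let $\pr(g)$ be a vertex of $Y$ nearest to $g$. Then
$$\dist(\pr(g),\pr(h))\le\dist(g,h)+22p.$$
\end{lem}

\begin{proof}
We claim that if a path $\sigma$ is a product of at most three geodesics, has its endpoints in $Y$, and has no inner vertex in $Y$, then its endpoints are at most $11p$ apart.

The lemma follows from the claim. If a geodesic $[g,h]$ misses $Y$, apply the claim to $[\pr(g),g][g,h][h,\pr(h)]$. Otherwise let $u$ and $v$ be its first and last vertices in $Y$. The claim gives $\dist(\pr(g),u)\le11p$ and $\dist(v,\pr(h))\le11p$.

To prove the claim we may assume that the endpoints are at least $2$ apart and, after deleting closed subpaths, that $\sigma$ is simple. Choose a path $\alpha$ in $Y$ with $\sigma\alpha$ closed, and a reduced diagram $\Delta$ for the label of $\sigma\alpha$, so that $\Delta$ has as few edges as possible. Map the $1$--skeleton of $\Delta$ to the Cayley graph, sending $\partial\Delta$ to $\sigma\alpha$. If $\partial\Delta$ visited a vertex twice, both visits would belong to $\alpha$, and we could delete the subdiagram bounded by the part of $\alpha$ between them. Hence $\Delta$ is a disc.

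Every nontrivial subpath of $\alpha$ lying on a cell $\Pi$ is a piece. Otherwise its two lifts to $\Gamma$, through $Y$ and through $\partial\Pi$, are related by an automorphism, so $\partial\Pi$ is mapped into $Y$. Deleting $\Pi$ and one edge of the subpath then contradicts minimality. This proves the claim if $\Delta$ has only one cell.

Otherwise, cut the $1$--skeleton into arcs at the vertices of degree at least $3$. Let $i(\Pi)$ and $e(\Pi)$ be the numbers of interior and exterior arcs of a cell $\Pi$, and let $m(\Pi)$ be the number of its exterior arcs containing an edge of $\alpha$. Since $\Delta$ is a disc, $i\ge e$. Put $\kappa=6-i-2e$. Euler's formula gives $\sum_\Pi\kappa(\Pi)\ge6$.

The boundary of $\Delta$ has at most four corners: the ends of $\alpha$ and the break points of $\sigma$. So at most four cells have a corner in the interior of an exterior arc. For them $\kappa\le6-3e\le4-m$. For any other cell, each of the $e-m$ exterior arcs not on $\alpha$ is geodesic. If $e-m\ge2$, then $\kappa\le6-3e\le-m$. If $e-m\le1$, then at least half of $\partial\Pi$ is covered by $i+m$ pieces, each shorter than $|\partial\Pi|/12$. Hence $i+m>6$, and again $\kappa\le-m$. Summing, we get $\sum_\Pi m(\Pi)\le10$. Thus $\alpha$ is a product of at most $11$ pieces, and $|\alpha|\le11p$.
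\end{proof}

\subsection{Approximation of length spaces by graphs}
Let $\mathcal G$ be the class of finite connected simplicial graphs with at least one edge and all valences at most $4$.

\begin{lem}\label{approx}
Let $S$ be a nonempty finite subset of a length space $M$, and let $\zeta>0$. There are a graph $\Theta\in\mathcal G$, metrized so that all edges have the same length $\eta$, a short map $f\colon\Theta\to M$, and a map $j$ from $S$ to the vertices of $\Theta$, such that $fj$ is the identity and $\dist(j(x),j(y))\le\dist(x,y)+\zeta$.
\end{lem}

\begin{proof}
The case $|S|=1$ is trivial. Otherwise, for each $x\in S$ take a path with vertices $(x,y)$, $y\in S$, and map it to the point $x$. For each pair $x\ne y$ choose a path in $M$ from $x$ to $y$ of length $\ell\le\dist(x,y)+\eta$. Join $(x,y)$ to $(y,x)$ by a chain of $\lceil\ell/\eta\rceil$ edges, mapped onto this path at constant speed. Put $j(x)=(x,x)$. Then $\dist(j(x),j(y))\le\dist(x,y)+(2|S|+2)\eta$, and it suffices to take $\eta$ small.
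\end{proof}

\section{Graphs with small cancellations}

For a graph $\Theta$, let $\Theta(t)$ be obtained by subdividing each edge into $t$ edges, each of length $1$.

\begin{prop}\label{labels}
There are a computable graph $\Gamma$ with a reduced labelling and a function $p(t)=O(\log t)$, $p(t)\ge1$, with the following properties.
\begin{enumerate}
\item[(i)] Each component is given as $\Theta(t)$, where $\Theta\in\mathcal G$ and $12p(t)<t$. Each $\Theta\in\mathcal G$ occurs with all sufficiently large $t$.
\item[(ii)] If a reduced path in a component $\Theta(t)$ has length at least $p(t)$, then no other path in $\Gamma$ has the same label.
\end{enumerate}
In particular, $\Gamma$ is admissible and $G(\Gamma)$ is recursively presented.
\end{prop}

\begin{proof}
Let $\beta(n)$ be obtained from the binary expansion of $n$ by the substitution $0\mapsto ab$, $1\mapsto ab^2$. Consider the infinite positive word
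$$\Omega=ab^3\beta(1)\,ab^3\beta(2)\,ab^3\beta(3)\cdots.$$
Each word $ab^3\beta(n)ab^3$ occurs in $\Omega$ exactly once. For $t\ge2$ and $n\le t^3$, the block $ab^3\beta(n)$ has length at most $16\log_2t$. Put $q(t)=\lceil48\log_2t\rceil$. A subword of length at least $q(t)$ within the first $t^3$ letters of $\Omega$ contains two consecutive blocks, so it occurs in $\Omega$ only once. Put $p(t)=4q(t)+12$, and fix $t_0\ge2$ such that $12p(t)<t$ for all $t\ge t_0$.

Enumerate $\mathcal G$ effectively. For each $t\ge t_0$, take the longest initial segment of this list having at most $t$ edges in total. The graphs $\Theta(t)$, with $\Theta$ in this segment, are the components of $\Gamma$ of \emph{level} $t$. This gives (i).

Orient the original edges and treat them in order of increasing level. For an edge of level $t$, write the next $t-4$ unused letters of $\Omega$ on its middle part, which we call a \emph{core}. Cores of level $t$ use only the first $t^3$ letters of $\Omega$. Two letters remain to be chosen at each end of the edge. Since valences are at most $4$, we can make the letters leaving each original vertex distinct. We then choose the letter between such a letter and a core so that it cancels with neither neighbour. The labelling is reduced, and all choices can be made algorithmically.

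A reduced path of length at least $2\ell+4$ contains either a whole core or a subpath of length $\ell$ inside a core. Let $\sigma$ be as in (ii), and let $\sigma'$ have the same label. Since $t-4\ge2q(t)+4$, the path $\sigma$ has a subpath of length $2q(t)+4$ inside a core. The corresponding subpath of $\sigma'$ contains either a subpath of length $q(t)$ inside a core, or a whole core, of some level $t'$ and of length $t'-4\ge q(t')$. In both cases we obtain corresponding subpaths of $\sigma$ and $\sigma'$, both inside cores, whose common label or its inverse occurs in $\Omega$ exactly once. Cores carry disjoint segments of the positive word $\Omega$, so these subpaths coincide. As the labelling is reduced, $\sigma=\sigma'$.
\end{proof}

\section{Embedding into a finitely presented group}

In this section we prove Theorem \ref{higman}. We use the following result (see also \cite[Theorem 3.1]{OO}).

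\begin{thm}[{Olshanskii \cite[Theorem 3]{Ol}}]\label{olsh}
A recursively presented group $L$ with a fixed finite generating set embeds into a finitely presented group $K$ with a finite generating set such that $|l|_K=|l|_L$ for all $l\in L$.
\end{thm}

Let $X$ be the given generating set of $H$. If $H$ is free on $X$, take $\widehat H=H$. Otherwise $H=\langle X\mid w_1,w_2,\dots\rangle$ for a computable sequence of nonempty reduced words, possibly with repetitions. Take new letters $c,y,z$. Let $F$ be the free group on $X\cup\{c\}$ and $E$ the free group on $\{y,z\}$. Put
$$v_i=c^iw_ic^{-i},\qquad \ell_i=\max_{j\le i}|v_j|,\qquad N_i=\ell_i^2+100i,\qquad u_i=\prod_{j=1}^{100}yz^{N_i+j},$$
and define
$$L=\langle X,c,y,z\mid v_i=u_i,\ i\ge1\rangle,\qquad L_m=\langle X,c,y,z\mid v_i=u_i,\ i\le m\rangle.$$
Killing $c,y,z$ gives short homomorphisms from $L$ and $L_m$ to $H$, all denoted by $\phi$.

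The $v_i$ freely generate a subgroup of $F$, because the subgroups $c^i\langle X\rangle c^{-i}$ generate their free product. The $u_i$ freely generate a subgroup of $E$, because less than half of each factor cancels in $u_i^{\pm1}u_j^{\pm1}$ unless the factors are mutually inverse. Therefore
$$L_m=F*_{V_m}E,\qquad V_m=\langle v_1,\dots,v_m\rangle.$$

\begin{lem}\label{ball}
The map $L_m\to L$ is an isometry between the balls of radius $N_{m+1}$ about the identity.
\end{lem}

\begin{proof}
A word $yz^ky$ occurs in at most one place in the cyclic words $(v_i^{-1}u_i)^{\pm1}$, $i\ge1$. Hence a piece of $v_i^{-1}u_i$, in the classical sense, has length at most $3(N_i+100)+2+\ell_i\le7N_i$. This relator is longer than $100N_i$, so the presentation of $L$ satisfies $C'(1/6)$. Dehn's algorithm, applied to a word of length at most $4N_{m+1}$, uses only the first $m$ relators. Thus such a word is trivial in $L$ if and only if it is trivial in $L_m$.
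\end{proof}

Let $\Lambda_m$ be the connected graph with vertex set $L_m/E$ in which $gE$ is adjacent to $gxE$ for all $g\in L_m$ and $x\in X\cup\{c\}$. The map $g\mapsto gE$ from $L_m$ to $\Lambda_m$ is short. So is the map $gE\mapsto\phi(g)$ from the vertices of $\Lambda_m$ to $H$.

\begin{lem}\label{slim}
Geodesic triangles in $\Lambda_m$ whose corners are vertices are $(3\ell_m+1)$--slim.
\end{lem}

\begin{proof}
Write $\ell=\ell_m$. It suffices to show that if $P$ is a geodesic and $P'$ is a simple path with the same endpoints, then every vertex $v$ of $P$ is within $3\ell$ of $P'$. Assume $v\notin P'$. Passing to subpaths, we may suppose that $P\cup P'$ is a simple cycle.

Each edge from $gE$ to $gxE$ of this cycle gives a path $gE,\,gF,\,gxE$ in the Bass--Serre tree of $L_m$. The resulting closed path visits no coset of $E$ twice. As it lies in a tree, it uses only one coset of $F$. After a translation, all edges of the cycle therefore join $fE$ to $fxE$ with $f\in F$.

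Let $fE$ and $f'E$ be the endpoints of $P$, where $f,f'\in F$. Let $I$ be the image in $\Lambda_m$ of the segment $[f,f']$ of the tree $\Cay(F)$. Let $Q$ be either $P$ or $P'$. Since $F\cap E=V_m$, there is a path from $f$ to $f'$ in $\Cay(F)$ made of lifts of the edges of $Q$ and of paths labelled $v_i^{\pm1}$, $i\le m$, whose endpoints are mapped into $Q$. This path covers $[f,f']$. Hence each vertex of $I$ is within $\ell$ of $Q$.

The vertex $v$ divides $P$ into two parts. Moving along $I$, we find two equal or adjacent vertices of $I$, one within $\ell$ of a vertex of the first part and the other within $\ell$ of a vertex of the second. These two vertices of $P$ are at most $2\ell+1$ apart. As $P$ is geodesic, one of them is within $\ell$ of $v$. So $v$ is within $2\ell$ of $I$, and within $3\ell$ of $P'$.
\end{proof}

\begin{prop}\label{tree}
For all $\omega$ and $d$, the map $\Cone(L,d)\to\Cone(H,d)$ induced by $\phi$ is a composition of short maps
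$$\Cone(L,d)\to T\to\Cone(H,d),$$
where $T$ is a complete $\R$--tree.
\end{prop}

\begin{proof}
Since $\ell_m\to\infty$, for almost all $n$ there is a largest $m=m(n)$ with $\ell_m\le d_n^{2/3}$. Then $N_{m(n)+1}>d_n^{4/3}$. By Lemma \ref{ball}, $\Cone(L,d)$ is the ultralimit of the spaces $(L_{m(n)},\dist/d_n)$. By Lemma \ref{slim}, the ultralimit $T$ of the spaces $(\Lambda_{m(n)},\dist/d_n)$, based at $E$, is a complete $\R$--tree. Take the limits of the maps $g\mapsto gE\mapsto\phi(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higman}]
Embed $L$ into $K$ by Theorem \ref{olsh}. Put $B=K\times H$ and
$$\widehat H=\langle B,s\mid s^{-1}(l,1)s=(l,\phi(l)),\ l\in L\rangle.$$
This is an HNN extension with associated subgroups $A_0=L\times1$ and $A_1=\{(l,\phi(l)):l\in L\}$. We generate it by $X$, $s$ and the generators of $K$.

\emph{Finite presentability.} This step is the rope trick. Take the relations of $K$, the relations saying that the generators of $K$ commute with $X$, and the HNN relations for the finitely many generators of $L$. In the group so presented, conjugate by $s$ the relation $v_i^{-1}u_i=1$ of $L\le K$. The result is the product of $v_i^{-1}u_i$, evaluated in $K$, and the word $w_i^{-1}$ in $X$. Hence $w_i=1$ for all $i$, and we have a finite presentation of $\widehat H$.

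\emph{The metric on $B$.} Below, $\dist$ is the metric of $\widehat H$. Killing $H$ and $s$ gives a short homomorphism $\widehat H\to K$. Hence, for $l\in L$ and $h\in H$,
\begin{equation}\label{edge}
|(l,h)|_{\widehat H}\ge|l|_K=|l|_L\ge|\phi(l)|_H.
\end{equation}
Let $e$ be an edge of the Bass--Serre tree at the vertex $B$. Let $W_e$ be the set of those $g\in\widehat H$ for which $e$ separates $gB$ from $B$. The sets $W_e$ partition $\widehat H\setminus B$. The vertices of $\Cay(\widehat H)$ outside $W_e$ and adjacent to $W_e$ form a left coset $C_e\subseteq B$ of $A_0$ or $A_1$.

The projection $\theta\colon(B,\dist)\to H$ is short. Indeed, cut a geodesic between two points of $B$ at its vertices in $B$. Each part is either an edge labelled by a generator of $K$ or $H$, or a path with both ends in one $C_e$. In the second case (\ref{edge}) applies. In particular, $H$ is isometrically embedded in $\widehat H$.

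\emph{The retraction.} Fix $\omega$ and $d$, and let $Y=\ulim B\subseteq\Cone(\widehat H,d)$. The map $\theta$ induces a short map $\theta_\omega\colon Y\to\Cone(H,d)$, which is the identity on $\Cone(H,d)$. We extend it to the whole cone.

For a sequence $\mathbf e=(e_n)$ of edges at $B$, considered up to equality for almost all $n$, put $U_{\mathbf e}=\ulim W_{e_n}$ and $Z_{\mathbf e}=\ulim C_{e_n}\subseteq U_{\mathbf e}\cap Y$. The cone is covered by $Y$ and the nonempty sets $U_{\mathbf e}$. Suppose that $x\in U_{\mathbf e}$, and that $x'$ lies in $Y$ or in $U_{\mathbf e'}$ with $\mathbf e'\ne\mathbf e$. Geodesics between representatives of $x$ and $x'$ meet $C_{e_n}$, so
\begin{equation}\label{gate}
\dist(x,x')=\dist(x,x'')+\dist(x'',x')\quad\text{for some }x''\in Z_{\mathbf e}.
\end{equation}
In particular, $Z_{\mathbf e}$ is nonempty, and $U_{\mathbf e}$ meets $Y$ and the other sets $U_{\mathbf e'}$ only in $Z_{\mathbf e}$. It is enough to extend $\theta_\omega|_{Z_{\mathbf e}}$ to a short map on $U_{\mathbf e}$ for each $\mathbf e$. By (\ref{gate}), these extensions together with $\theta_\omega$ form a well--defined short map.

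If almost all $C_{e_n}$ are cosets of $A_0$, then $\theta_\omega$ is constant on $Z_{\mathbf e}$, and we extend it by that constant. Otherwise $C_{e_n}=b_nA_1$ for almost all $n$, where $(b_n)$ represents a point of $Z_{\mathbf e}$. By (\ref{edge}), the maps $b_n(l,\phi(l))\mapsto l$ induce a short map $Z_{\mathbf e}\to\Cone(L,d)$. We have $\theta(b_n(l,\phi(l)))=\theta(b_n)\phi(l)$, and multiplication by $(\theta(b_n))$ is an isometry of $\Cone(H,d)$. By Proposition \ref{tree}, $\theta_\omega|_{Z_{\mathbf e}}$ is therefore a composition of short maps $Z_{\mathbf e}\to T\to\Cone(H,d)$. Since $T$ is injective, the first of them has a short extension to $U_{\mathbf e}$.
\end{proof}

\section{Main construction}

We prove a little more than the first assertion of Theorem \ref{main}, since this is needed for uncountable groups.

\begin{defn}\label{univ}
A group $G$ with a word metric is \emph{universal} if the following holds. Let $(M,o)$ be a pointed length space, and let $S_1\subseteq S_2\subseteq\cdots$ be finite subsets of $M$ containing $o$. Then for all $\omega$ and $d$ there are integers $k(n)$ with $\ulim k(n)=\infty$ and short maps
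$$\ulim S_{k(n)}\xrightarrow{\ \iota\ }\Cone(G,d)\xrightarrow{\ \rho\ }M^\omega,$$
preserving base points, whose composition is the inclusion.
\end{defn}

From now on $\Gamma$ is the graph of Proposition \ref{labels} and $H=G(\Gamma)$.

\begin{prop}\label{Huniv}
The group $H$ is universal.
\end{prop}

\begin{proof}
Apply Lemma \ref{approx} to $S_k$ with $\zeta=1/k$, obtaining $\Theta_k,\eta_k,f_k,j_k$. For a real number $r>0$ put $t=\lceil\eta_kr\rceil$. The metric of $\Theta_k(t)$ divided by $r$ is the metric of $\Theta_k$ multiplied by $t/(\eta_kr)$. This factor is at least $1$ and tends to $1$ as $r\to\infty$.

For large $r$, the graph $\Theta_k(t)$ is a component of $\Gamma$. Embed it isometrically in $\Cay(H)$ by (G1), sending $j_k(o)$ to $1$. Now $j_k$ is a map $S_k\to H$. With $\pr$ as in Lemma \ref{proj}, we also have the map $\rho_k=f_k\circ\pr\colon H\to M$, and $\rho_kj_k$ is the identity. Since $p(t)/r\to0$, there is $r_k$ such that for all $r\ge r_k$ these maps are defined and satisfy
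\begin{align*}
\tfrac1r\dist(j_k(x),j_k(y))&\le\dist(x,y)+\tfrac2k &&(x,y\in S_k),\\
\dist(\rho_k(g),\rho_k(h))&\le\tfrac1r\dist(g,h)+\tfrac1k &&(g,h\in H).
\end{align*}
Let $k(n)$ be the largest $k\le d_n$ with $r_k\le d_n$. It is defined for almost all $n$, and $\ulim k(n)=\infty$. The limits of the two maps, taken with $k=k(n)$ and $r=d_n$, are the required $\iota$ and $\rho$.
\end{proof}

By Theorem \ref{higman}, the finitely presented group $\widehat H$ is universal as well. It remains to pass to two generators without losing the isometry.

\begin{prop}\label{Guniv}
There is a finitely presented group $G$, generated by $a,b$, which is universal for the corresponding word metric.
\end{prop}

\begin{proof}
Let $x_1,x_2,s_1,\dots,s_m$ be the generators of $\widehat H$, where $x_1,x_2$ are the generators of $H$. Put $\ell=m+3$. Let $R$ be the wedge of circles of length $\ell$ indexed by these generators.

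Define $\Theta\in\mathcal G$ as follows. Start with the circles $x_1$ and $x_2$ of $R$, each divided into $\ell$ edges. Attach cycles $\lambda_1,\dots,\lambda_m$ of length $3\ell$ at distinct vertices of $x_1$ other than the base point. Let $\tau_i$ be the initial segment of $x_1$ ending at $\lambda_i$. Define $\mu\colon\Theta\to R$ to be the identity on $x_1\cup x_2$ and to send $\lambda_i$ at constant speed onto $\tau_i^{-1}s_i\tau_i$. This map is short and induces an isomorphism of fundamental groups.

Let $\widetilde\Theta$ be the regular cover of $\Theta$ given by $\pi_1(\Theta)\cong\pi_1(R)\to\widehat H$. The component of the preimage of $x_1\cup x_2$ at the base point is a copy of $\Cay(H)$. Lifting $\mu$, we obtain maps
\begin{equation}\label{chain}
\Cay(H)\to\widetilde\Theta\to\Cay(\widehat H)
\end{equation}
whose composition is the inclusion. They are short if the edges of both Cayley graphs are given length $\ell$.

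Fix $t$ such that $\Theta(t)$ is a component of $\Gamma$, and lift its labelling to $\widetilde\Theta(t)$. Two paths in the cover with the same projection differ by a deck transformation, which preserves labels. By Proposition \ref{labels}(ii), pieces of the labelled graph $\widetilde\Theta(t)$ are therefore shorter than $p(t)$. So this graph is admissible. Put $G=G(\widetilde\Theta(t))$.

Since $\widehat H$ is finitely presented, $\pi_1(\widetilde\Theta)$ is the normal closure in $\pi_1(\Theta)$ of finitely many loops. Their labels form a finite set of defining relators for $G$.

By (G1) and Lemma \ref{proj}, $\Cone(\widetilde\Theta(t),d)$ is a short retract of $\Cone(G,d)$. Put $d'=(d_n/(\ell t))$. By (\ref{chain}) and Theorem \ref{higman}, there are short maps
$$\Cone(H,d')\to\Cone(\widetilde\Theta(t),d)\to\Cone(\widehat H,d')\to\Cone(H,d')$$
whose composition is the identity. Thus $\Cone(H,d')$ is a short retract of $\Cone(G,d)$, and $G$ is universal by Proposition \ref{Huniv}.
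\end{proof}

\section{Fundamental groups of the cones}

\subsection{Subgroups and retracts}
Let $G$ be the group of Proposition \ref{Guniv} and let $\mathcal C=\Cone(G,d)$.

\begin{proof}[Proof of Theorem \ref{main}]
In Definition \ref{univ}, choose the sets $S_k$ with dense union. Then $\ulim S_{k(n)}$ contains the diagonal copy of $M$, and we restrict $\iota$ to it. The maps $\iota$ and $\rho$ are short and $\rho\iota$ is isometric, so $\iota$ is isometric.

Part (b) follows from $M^\omega=M$. For the other two parts, let $\gamma\colon\partial D\to M$ be a map of a sphere such that $\iota\gamma$ is null--homotopic. Applying $\rho$, we see that $\gamma$ has a $\delta$--filling $f$ in $M^\omega$ for some $\delta$. Part (a) now follows from Lemma \ref{local} with $\gamma_n=\gamma$.

For (c), let $\Phi\subset D$ be finite and let $\eta>0$. Represent the points $f(z)$, $z\in\Phi$, by sequences. For almost all $n$, their $n$th terms give a map $\Phi\to M$ satisfying the inequalities of Lemma \ref{fill}. An isometric embedding of $M$ into an ultralimit, over any non--principal ultrafilter on $\N$, preserves these inequalities. By that lemma, the image of $\gamma$ is null--homotopic there.
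\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) A countable connected CW--complex is homotopy equivalent to an increasing union of finite connected simplicial complexes $K_i$, and hence to the telescope $\bigcup_iK_i\times[i,i+1]$. Give the telescope its standard piecewise Euclidean length metric. The height function is short and has compact sublevel sets, so this metric is proper. Apply Theorem \ref{main}(b).

(b) Let $Q$ be the free product of all finitely presented groups, one from each isomorphism class. Write $Q$ as an increasing union of finite sets $Q_k$. Let $M$ be the complex with one vertex, a loop $e_g$ for each $g\in Q$, and a unit equilateral triangle with boundary $e_ge_he_{gh}^{-1}$ for each pair $g,h$. Give it the length metric. Its second barycentric subdivision is a simplicial complex with finitely many shapes of cells. Hence $\pi_1(M)=Q$, and all sets of sufficiently small diameter lie in open stars of vertices, so (M3) holds.

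Let $M_k$ be the finite subcomplex formed by the loops $e_g$, $g\in Q_k$, and the triangles all of whose sides are among them. Choose increasing finite $1/k$--dense sets $S_k\subset M_k$ containing the vertex. Take $k(n)$, $\iota$ and $\rho$ from Definition \ref{univ}. The domain of $\iota$ is $Z=\ulim M_{k(n)}$.

Let $Q^*$ be the algebraic ultrapower of $Q$, and let $P\subseteq Q^*$ be the ultraproduct of the sets $Q_{k(n)}$. Then $Q\subseteq P$. The structure $(Q^*,\cdot,P)$ is $\aleph_1$--saturated, so every model of its theory of cardinality at most $\aleph_1$ embeds elementarily into it \cite[Theorems 6.1.1 and 5.1.14]{CK}. Let $A$ be a group of cardinality at most $\aleph_1$. A finite part of the multiplication table of $A$ is realized by distinct elements in the finitely presented group which it defines, and hence in $P$. By the compactness and L\"owenheim--Skolem theorems, $A$ embeds into such a model, with image in the set interpreting $P$. So we may regard $A$ as a subgroup of $Q^*$ contained in $P$.

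For $g=(g_n)\in A$, let $\gamma_g$ be the limit of the loops $e_{g_n}$. It lies in $Z$. The limit of the appropriate triangles shows that $\gamma_g\gamma_h$ is homotopic to $\gamma_{gh}$ in $Z$. Thus $g\mapsto[\iota\gamma_g]$ is a homomorphism $A\to\pi_1(\mathcal C)$. If $g$ lies in its kernel, then $\gamma_g=\rho\iota\gamma_g$ is null--homotopic in $M^\omega$. By Lemma \ref{local}, $g_n=1$ for almost all $n$.
\end{proof}

\subsection{Countable fundamental groups}
Now let $G$ be an arbitrary finitely generated group. Let $o$ be the base point of $\mathcal C=\Cone(G,d)$, and suppose that $\pi=\pi_1(\mathcal C,o)$ is countable.

The next lemma adapts Pawlikowski's proof \cite{Pa} of a theorem of Shelah on compact metric spaces, with Lemma \ref{fill} in place of compactness. Related criteria for uncountability are given in \cite{CoK}.

\begin{lem}\label{slsc}
The space $\mathcal C$ satisfies {\rm (M3)}.
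\end{lem}

\begin{proof}
Otherwise, by homogeneity, there are essential loops $\gamma_1,\gamma_2,\dots$ at $o$ with diameters tending to $0$. For $\xi\in\{0,1\}^\N$ define a loop $\gamma_\xi$ as follows. On the interval $[2^{-k},2^{1-k}]$ it runs through $\gamma_k$ if $\xi_k=1$ and stays at $o$ otherwise. This loop depends continuously on $\xi$ in the uniform metric. Call $\xi$ and $\xi'$ equivalent if $[\gamma_\xi]=[\gamma_{\xi'}]$ in $\pi$. Sequences that differ in exactly one place are not equivalent.

The continuous pseudometrics on the disc $D$ form a closed subset of the separable Banach space $C(D\times D)$. Fix $\xi'$. By Lemma \ref{fill}, the pairs $(\xi,\delta)$ for which $\gamma_\xi\gamma_{\xi'}^{-1}$ has a $\delta$--filling form a closed set. So every equivalence class is analytic and has the Baire property. There are countably many classes, so one of them is comeagre in some cylinder. Changing one coordinate not fixed by the cylinder is a homeomorphism of the cylinder, and the class meets its image under this homeomorphism. This is a contradiction.
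\end{proof}

Fix $R>0$. Let $\mathcal W_n$ be the set of words, not necessarily reduced, that have length at most $Rd_n$ and are trivial in $G$. We view $v\in\mathcal W_n$ as a loop $[0,1]\to\Cay(G)$ of constant speed based at $1$. A sequence $u=(u_n)\in\prod\mathcal W_n$ has a limit loop in $\mathcal C$, whose class we denote by $[u]\in\pi$.

\begin{lem}\label{finite}
There are a finite set $\Phi\subseteq\pi$ and maps $c_n\colon\mathcal W_n\to\Phi$ such that, for every $u\in\prod\mathcal W_n$, we have $[u]=c_n(u_n)$ for almost all $n$.
\end{lem}

\begin{proof}
Let $\e$ be given by Lemma \ref{slsc}. For $v,v'\in\mathcal W_n$ write $v\sim_kv'$ if $k\ge10R/\e$ and there is a map $h\colon\{0,\dots,k\}^2\to\Cay(G)$ which sends neighbouring points to points at most $\e d_n/10$ apart and satisfies
$$h(i,0)=v(i/k),\qquad h(i,k)=v'(i/k),\qquad h(0,i)=h(k,i)=1.$$
Then $[u]=[u']$ if and only if there is $k$ such that $u_n\sim_ku'_n$ for almost all $n$. Indeed, a homotopy gives such grids by uniform continuity. Conversely, take the limit of the grids. Join neighbouring points by arcs of the two loops in the bottom and top rows, and by geodesics elsewhere. Each square has perimeter less than $\e$ and can be filled.

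Choose sequences $u^1,u^2,\dots$ representing all classes of the form $[u]$. We claim that there is $k$ such that, for almost all $n$, each $v\in\mathcal W_n$ satisfies $v\sim_ju^i_n$ for some $i,j\le k$. If not, then for each $k$ there is a counterexample in $\mathcal W_n$ for almost all $n$. Let $v_n$ be a counterexample for the largest possible $k\le n$. These values of $k$ tend to infinity along $\omega$. Hence $[(v_n)]\ne[u^i]$ for all $i$, which is absurd.

Put $\Phi=\{[u^1],\dots,[u^k]\}$ and $c_n(v)=[u^i]$, with $i$ chosen as in the claim. For the remaining $n$ define $c_n$ arbitrarily. Given $u$, the pair $(i,j)$ chosen for $u_n$ is the same for almost all $n$. Therefore $[u]=[u^i]=c_n(u_n)$ for almost all $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
By Lemma \ref{slsc}, every loop at $o$ is homotopic to a product of finitely many limits of geodesics of $\Cay(G)$. So any two elements of $\pi$ can be written as $[u]$ and $[w]$, where $|u_n|,|w_n|\le Rd_n/3$ for a suitable $R$. Take the maps $c_n$ for this $R$.

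The group $G$ acts on $\mathcal C$ by left multiplication and fixes $o$. Hence it acts on $\pi$. If $s$ is a generator or the inverse of a generator, then $[(sv_ns^{-1})]=s\cdot[(v_n)]$. It follows that, for almost all $n$,
\begin{equation}\label{conj}
c_n(svs^{-1})=s\cdot c_n(v)\quad\text{for all letters $s$ and all words $v$ with }svs^{-1}\in\mathcal W_n.
\end{equation}
Indeed, otherwise we could choose counterexamples for almost all $n$ with one and the same $s$, contrary to Lemma \ref{finite}.

Apply (\ref{conj}) once for each letter of $w_n$. Since $w_n$ represents the identity of $G$, we obtain
$$c_n(w_nu_nw_n^{-1})=w_n\cdot c_n(u_n)=c_n(u_n)$$
for almost all $n$. By Lemma \ref{finite}, $[w][u][w]^{-1}=[u]$.
\end{proof}

\section{Concluding remarks and questions}

Conditions (M1) and (M2) alone do not guarantee a $\pi_1$--injective isometric embedding. A flat cone of angle $\pi$ with its apex removed satisfies both and has fundamental group $\Z$. Its completion is contractible, so every isometric embedding into a complete space kills this group. Thus some hypothesis is needed in parts (a) and (b) of Theorem \ref{main}. By part (c), our embedding is $\pi_1$--injective whenever any isometric embedding into a cone is.

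In general, the retractions in Theorem \ref{higman} are not induced by a coarsely Lipschitz retraction $\widehat H\to H$, since such a map forces $H$ to be finitely presented \cite{Al}. We also have little control over the rest of the cone of $\widehat H$, which contains a cone of the group $K$.

Two questions remain after Corollary \ref{cor} and Theorem \ref{abelian}.

\begin{prob}
Is every countable abelian group the fundamental group of an asymptotic cone of a finitely generated group?
\end{prob}

\begin{prob}
Can one prove without the Continuum Hypothesis that every group of cardinality continuum embeds into the fundamental group of such a cone?
\end{prob}

\end{document}
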